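\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Sec}{\operatorname{Sec}}
\newcommand{\aut}{\mathfrak{aut}}

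\title[Exceptional adjoint varieties]{On the homeomorphism type of the exceptional adjoint varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\tableofcontents

\begin{abstract}
We prove the analogue of the Hirzebruch--Kodaira theorem for the adjoint varieties of the five exceptional groups: a compact K\"ahler manifold homeomorphic to one of them is biholomorphic to it. For $E_6$ and $E_7$ we show more, namely that the adjoint variety is determined among Fano manifolds of Picard number one by its dimension, its index and its second Chern character.
\end{abstract}

\section{Introduction}

All varieties are complex and carry their Euclidean topology. By $\PP(V)$ we mean the space of lines in $V$.

\begin{definition}
Let $G$ be a simple algebraic group with Lie algebra $\mathfrak g$. The {\it adjoint variety} $X_G$ is the unique closed orbit of $G$ in $\PP(\mathfrak g)$.
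\end{definition}

The adjoint varieties are the homogeneous contact Fano manifolds, or equivalently the twistor spaces of the Wolf spaces. For $G=G_2,F_4,E_6,E_7,E_8$ their dimensions are $5,15,21,33,57$. We study for these manifolds the main problem of Oguiso and Peternell \cite{OP17}.

\begin{problem}\label{prob}
Given a projective manifold $X$, find all projective manifolds homeomorphic to $X$.
\end{problem}

For simply connected $X$ of dimension at least three, the classical complete answers concern projective spaces (Hirzebruch--Kodaira \cite{HK57}, Yau \cite{Ya77}) and odd-dimensional quadrics (Brieskorn \cite{Br64}). Fano threefolds were investigated by Campana--Peternell \cite{CP94}, and del Pezzo manifolds in \cite{OP17}. In these works, Riemann--Roch determines the Fano index and a classification theorem then identifies the manifold. Such theorems are available only when the index is close to the dimension. The index of an adjoint variety of exceptional type is about half its dimension.

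Our main result is the following

\begin{theorem}\label{main}
Let $G$ be one of $G_2,F_4,E_6,E_7,E_8$. Every compact K\"ahler manifold homeomorphic to $X_G$ is biholomorphic to $X_G$.
\end{theorem}

This solves Problem \ref{prob} completely for these five manifolds. Nothing is assumed about the orientation or about the Kodaira dimension. In particular, no exotic smoothing of $X_G$ admits a K\"ahler structure.

The closest earlier result known to us is Hwang's theorem \cite{Hw97} that these manifolds are rigid under Fano deformation. It is contained in Theorem \ref{main}, by Ehresmann's theorem. In Hwang's setting the lines on the unknown manifold are limits of lines on $X_G$, whereas here there is no family to take limits in. Nor is a contact structure given, so the recent proofs of the LeBrun--Salamon conjecture \cite{HLW26}, \cite{OAI26} do not apply. We do not use them.

The case of $G_2$ follows quickly from Mukai's classification. We label the other groups by $a=1,2,4,8$ and write $X_a$ for $X_G$. The variety of lines through a point of $X_a$ is a Legendrian variety $Z_a\subset\PP^{6a+7}$, and the variety of lines through a point of $Z_a$ is a Severi variety $S_a\subset \PP^{3a+2}$; see \cite{LM01}.
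$$
\begin{array}{c|cccc|c|c}
a&1&2&4&8&\text{dimension}&\text{index}\\ \hline
G&F_4&E_6&E_7&E_8&&\\
X_a&F_4/P_1&E_6/P_2&E_7/P_1&E_8/P_8&6a+9&3a+5\\
Z_a&LG(3,6)&G(3,6)&D_6/P_6&E_7/P_7&3a+3&2a+2\\
S_a&v_2(\PP^2)&\PP^2\times\PP^2&G(2,6)&E_6/P_1&2a&
\end{array}
$$
We deduce Theorem \ref{main} from a numerical characterization.

\begin{theorem}\label{num}
Let $a\in\{1,2,4,8\}$, and let $Y$ be a Fano manifold with ${\rm Pic}(Y)=\Z L$ such that
$$\dim Y=6a+9,\qquad -K_Y=(3a+5)L,\qquad \ch_2(Y)=\frac{a+1}{2}L^2 .$$
\begin{enumerate}
\item If $a=2$ or $a=4$, then $Y\simeq X_a$.
\item If $a=1$ and $L^3$ is $2$-divisible in $H^6(Y,\Z)$, then $Y\simeq X_1$.
\item Let $a=8$. Assume that $h^0(Y,T_Y)\ge 248$, that $\ch_3(Y)\in\Q L^3$, and that $\ch_4(Y)$ is the same rational multiple of $L^4$ as on $X_8$. Then $Y\simeq X_8$.
\end{enumerate}
\end{theorem}

The proof runs down the table. By a formula of Araujo--Castravet \cite{AC12}, the lines through a general point of $Y$ form a manifold $\sK$ with the dimension and index of $Z_a$. We show in Section \ref{s4} that $\sK$ is connected. We then pass to the variety $\sL$ of lines through a general point of $\sK$; iterated families of this kind appear in \cite{AC12} and \cite{Su16}. If the secant lines of $\sL$ do not fill the ambient space, Zak's theorem gives $\sL=S_a$, and Mok's recognition theorem leads back up to $Y$. The main work is to exclude the other possibility. For $E_6$ and $E_7$ we count quadrics (Section \ref{s5}). For $E_8$ we compare the vector fields on $Y$ with the entry loci of $\sL$ (Section \ref{s6}). That section adapts the prolongation method of Hwang--Mok \cite{HM05}, and its parity argument is in the spirit of Russo \cite{Ru09}. The idea of producing symmetries by an index formula is borrowed from Salamon \cite{Sa82}.

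\begin{remark}
Theorem \ref{main} is false for $G=B_3$, because $X_G$ then has a smooth non-homogeneous degeneration (Pasquier--Perrin \cite{PP10}). We do not settle the orthogonal groups; see Question \ref{que}. The questions of \cite{OP17} on Calabi--Yau threefolds and hyperk\"ahler fourfolds are also left open here. For the state of the former, see \cite{Li26}.
\end{remark}

\section{Preliminaries from differential topology}\label{s2}

Let $G$ be exceptional and $X=X_G$, of dimension $n$ and index $r$, with ample generator $L_X$. Then $n$ is odd, the odd Betti numbers vanish, and $b_2(X)=b_4(X)=1$. By Bott's theorem, $\chi(T_X)=\dim\mathfrak g$.

\begin{proposition}\label{top}
Let $Y$ be a compact K\"ahler manifold homeomorphic to $X$. Then $Y$ is a Fano manifold with ${\rm Pic}(Y)=\Z L$, $L$ ample, and there is an orientation preserving homeomorphism $\varphi:Y\to X$ such that
\begin{enumerate}
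\item $\varphi^*L_X=L$ and $-K_Y=rL$;
\item $\varphi^*\ch_{2j}(X)=\ch_{2j}(Y)$ in rational cohomology for all $j$.
\end{enumerate}
Moreover $h^0(Y,T_Y)\ge\dim\mathfrak g$.
\end{proposition}

\begin{proof}
Since $X$ is defined over $\mathbb R$ and $n$ is odd, complex conjugation reverses its orientation. So we may choose $\varphi$ orientation preserving. As $Y$ is simply connected and K\"ahler with $b_2=1$, it is projective with ${\rm Pic}(Y)=H^2(Y,\Z)=\Z L$. From $L^n>0$ and $n$ odd we get $\varphi^*L_X=L$. Assertion (2) is Novikov's theorem on the invariance of rational Pontrjagin classes \cite{No65}.

For (1) we argue as in \cite{HK57} and \cite{OP17}. The invariance of the second Stiefel--Whitney class gives $c_1(Y)=(r+2s)L$ with $s\in\Z$. The Todd class is $e^{c_1/2}\hat A$, so $\chi(\sO_Y)=\chi(X,sL_X)$. The left side is at least $1$, because $Y$ has no odd rational cohomology. If $s<0$, the right side is $-h^n(X,sL_X)\le0$ by Kodaira vanishing. Hence $s\ge0$ and $Y$ is Fano. Now $1=\chi(\sO_Y)=h^0(X,sL_X)$ forces $s=0$.

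The character of $T\oplus\Omega^1$ involves only the $\ch_{2j}$. Therefore
$$\chi(T_Y)+\chi(\Omega^1_Y)=\chi(T_X)+\chi(\Omega^1_X)=\dim\mathfrak g-1 .$$
Here $\chi(\Omega^1_Y)=-\sum_{q\ \rm odd}h^{1,q}(Y)\le-1$. Since $H^q(Y,T_Y)=0$ for $q\ge2$ by Akizuki--Nakano vanishing, $h^0(T_Y)\ge\chi(T_Y)\ge\dim\mathfrak g$.
\end{proof}

\noindent{\it Theorem \ref{num} implies Theorem \ref{main}.}
For $G=G_2$, Proposition \ref{top} says that $Y$ is a Fano $5$-fold with $b_2=1$, of index $3$ and degree $18$. By \cite{Mu89} and \cite{Me99}, $X_G$ is the only such manifold.

For the other groups, formula (\ref{ac}) below, applied to $X_a$ and $Z_a$, gives $\ch_2(X_a)=\frac{a+1}2L_X^2$. On $X_1$ the class $L_X^3$ is twice a Schubert class, by the Chevalley formula. On $X_8$ we have $b_6=b_8=1$. Thus Proposition \ref{top} supplies all the hypotheses of Theorem \ref{num}. \qed

\section{Preliminaries on lines}\label{s3}

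Let $M$ be a Fano manifold with ${\rm Pic}(M)=\Z L$ and $-K_M=rL$. A {\it line} is a rational curve of $L$-degree one; we do not assume that $L$ has sections. If $2r\ge\dim M+1$, then lines cover $M$. Indeed, otherwise every rational curve through a general point would have anticanonical degree at least $\dim M+1$, and $M$ would be a projective space by \cite{CMSB02}, which is covered by lines.

Fix a covering component $\sM$ of the normalized space of lines. It is projective. Let $\pi:\sU\to\sM$ be the universal $\PP^1$-bundle and $e:\sU\to M$ the evaluation map, which is smooth along every free line. For general $x\in M$ all lines through $x$ are free, and $\sK_x=e^{-1}(x)$ is smooth of pure dimension $r-2$. The tangent map
$$\tau:\sK_x\to\PP(T_xM)$$
is a finite morphism \cite{Ke02}, birational onto its image $\sC_x$ \cite{HM04}. We put $\psi=\tau^*\sO(1)$. Hats denote affine cones, and $\hat T_\alpha$ is the tangent space of a cone at a point $\alpha$.

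\begin{theorem}\label{known}
In this situation the following hold.
\begin{enumerate}
\item {\rm(\cite[Proposition 1.3]{AC12})} If $\ch_j(M)=y_jL^j$ for $1\le j\le l+1$, where $l\le3$, then
\begin{equation}\label{ac}
\ch_l(\sK_x)=\Big(y_{l+1}+\frac12y_l+\frac1{12}y_{l-1}-\frac1{l!}\Big)\psi^l ,
\end{equation}
where $y_0$ is to be read as $0$.
\item {\rm(\cite[Section 2]{Hw01})} Suppose that $\sC_x$ is irreducible and $\hat\sC_x$ spans $W\ne T_xM$. Then the Frobenius tensor $\omega:\Lambda^2W\to T_xM/W$ is non-zero, and $\omega(\alpha,\hat T_\alpha)=0$ for general $\alpha\in\hat\sC_x$.
\item {\rm(\cite[Theorem 2.5]{Hw01})} If $\sC_x$ is smooth and $2\dim\sC_x\ge\dim M-1$, then $\sC_x$ spans $\PP(T_xM)$.
\item {\rm(\cite{Mo08})} Let $M_0$ be a Hermitian symmetric space or a homogeneous contact manifold, of Picard number one. If $\sC_x\subset\PP(T_xM)$ is projectively equivalent to the corresponding variety of $M_0$, then $M\simeq M_0$.
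\end{enumerate}
\end{theorem}

The lines through $x$ form a $\PP^1$-bundle over $\sK_x$. It has a section $\Delta$, contracted to $x$, with normal bundle $\psi^{-1}$. On this bundle $e^*L=\Delta+\pi^*\psi$, so that
\begin{equation}\label{trans}
\pi_*e^*L^j=\psi^{j-1}\quad\text{in }H^*(\sK_x,\Z).
\end{equation}

\begin{lemma}\label{smooth}
Assume that $2r>\dim M+2$ and that sections of $L$ define a morphism which is birational onto its image. Then $\sK_x\simeq\sC_x$, and $\sC_x$ is smooth, irreducible and spans $\PP(T_xM)$.
\end{lemma}

\begin{proof}
The morphism is an embedding over a neighbourhood of the image of $x$, and it maps lines isomorphically to lines. So a line through $x$ is determined by its tangent direction. Its normal bundle embeds as a sheaf in a sum of copies of $\sO(1)$, so it has no summand of degree $\ge2$. This means that $\tau$ is an immersion. Hence $\tau$ is an embedding. As $2(r-2)\ge\dim M-1$, two components of $\sC_x$ would meet. The last assertion is Theorem \ref{known}(3).
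\end{proof}

\section{Connectedness of the family of lines}\label{s4}

\begin{proposition}\label{conn}
Let $Y$ be a Fano manifold of dimension $2k+1$ with ${\rm Pic}(Y)=\Z L$ and $-K_Y=(k+1)L$. Fix a covering family of lines. If no component of $\sC_x$ is a linear space or a quadric in its span, then $\sK_x$ is irreducible for general $x$.
\end{proposition}

\begin{proof}
Let $\sU\xrightarrow{e'}Y'\xrightarrow{\nu}Y$ be the Stein factorization of $e$. We must show that $\nu$ is an isomorphism. Let $N\subset Y'$ be the locus where $\nu$ is not \'etale. Let $Y^0\subset Y'$ be the preimage of the dense open subset of $Y$ that lies on no non-free member of $\sM$. By means of $e'$ we regard lines as curves in $Y'$.

{\it A free line does not meet $N$.} Indeed, $e$ is smooth along it, so $\nu$ has a local section through each of its points. As $Y'$ is normal, $\nu$ is \'etale there.

For $y\in Y^0$, the lines through $y$ form a connected manifold of dimension $k-1$. They sweep out a variety $C_y\subset Y'$ of dimension $k$. Put $\mathcal X=\sU\times_\sM\sU$, with evaluations $e_1,e_2:\mathcal X\to Y'$, and $\mathcal X^0=e_1^{-1}(Y^0)$. The map $e_2$ is smooth on $\mathcal X^0$ and sends it into $Y'\setminus N$. The fibre product
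$$\mathcal Z=\mathcal X^0\times_{e_2,\,Y',\,e_1}\mathcal X$$
parametrizes chains of two lines from a point $y\in Y^0$ to a point $z\in Y'$. It is proper over $Y^0$. It is smooth over $\mathcal X$ with irreducible general fibre, hence irreducible.

A line that meets $N$ without lying in $N$ is non-free, and it meets $N$ in finitely many points. So $\{e_1\notin N,\ e_2\in N\}$ has codimension at least $2$ in $\mathcal X$. Consequently
\begin{equation}\label{codim}
\{z\in N\}\ \text{ has codimension at least $2$ in }\mathcal Z .
\end{equation}
For general $y$, let $S_y\subset Y'$ be the set of end points of the chains starting at $y$. It is the closure of the union of the $C_w$, for $w\in C_y$ general, and so it is irreducible.

\begin{claim}\label{cl1}
$\dim S_y\ge k+2$.
\end{claim}

\begin{proof}
Suppose not. For a general line $\ell$ through $y$, let $C(\ell)$ be the closure of $\bigcup_{w\in\ell\cap Y^0}C_w$. Then $C_y\subset C(\ell)\subset S_y$. If $\dim C(\ell)=k$, then $C(\ell)=C_y$ for general $\ell$, whence $S_y=C_y$. Otherwise $C(\ell)=S_y$ for dimension reasons. In both cases $S_y=C(\ell)$. Therefore $S_w=S_y$ for general $w\in\ell$, and then also for general $w\in S_y$.

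Let $Z$ be the normalization of $S_y$, let $m=\dim Z\in\{k,k+1\}$, and let $Z'\to Z$ be a resolution. A $(k-1)$-dimensional family of lines passes through a general point of $Z'$, so these lines have $-K_{Z'}\cdot\ell\ge k+1$. Hence $K_{Z'}+tL$ has no sections for $t\le k$. By Kawamata--Viehweg vanishing and duality, $\chi(Z',-tL)=0$ for $1\le t\le m-1$. Two general points of $Z'$ are joined by a chain of two free lines, so $Z'$ is rationally connected and $\chi(\sO_{Z'})=1$. These values give
$$\chi(Z',tL)=L^m\binom{t+m-1}{m}+\binom{t+m-1}{m-1}.$$
Thus $(Z,L)$ has sectional genus zero. By H\"oring \cite{Ho10}, a normal quasi-polarized variety of sectional genus zero has $\Delta$-genus zero. As $L$ is ample on $Z$, it embeds $Z$ as a variety of minimal degree \cite[Sections 4, 5]{Fj90}.

So $Z$ is a projective space, a quadric, or a (possibly trivial) cone over a rational normal scroll or over the Veronese surface. In each case, the tangent directions of the lines through a general point form a union of linear spaces and quadrics. All these lines map to lines of $Y$, and $\sM$ is a component of the space of lines. Hence a component of $\sC_x$ is a linear space or a quadric, contrary to the assumption.
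\end{proof}

\begin{claim}\label{cl2}
Let $\ell\subset Y$ be a general line and $p\in\ell$ a general point. Through every $z\in\nu^{-1}(p)$ there is a lift of $\ell$ to $Y'$.
\end{claim}

\begin{proof}
Let $\mathcal W$ parametrize the pairs consisting of a chain in $\mathcal Z$ from $y$ to $z$, and an element of $\mathcal X^0$ from $x$ to $z'$, such that $\nu(z)=\nu(z')$. The projection $\mathcal W\to\mathcal Z$ is smooth. So $\{z\in N\}$ has codimension at least $2$ in $\mathcal W$, by (\ref{codim}). The map $(x,y):\mathcal W\to Y^0\times Y^0$ is proper. A general triple $(\ell,p,z)$ as in the claim comes from a general point $w$ of some component of $\mathcal W$, with $\ell$ the line from $x$ to $z'$.

Let $F$ be the component through $w$ of the fibre of $(x,y)$. Near $w$, it maps onto the intersection of a smooth branch of $\nu(S_y)$ with a smooth branch of $\nu(C_x)$. By Claim \ref{cl1}, this intersection has dimension at least $(k+2)+k-(2k+1)=1$. Hence $z$ is non-constant on $F$. Moreover $F$ is projective, and $\{z\in N\}$ has codimension at least $2$ in $F$. So there is a smooth projective curve $\Gamma\to F$ through $w$ on which $z$ is non-constant and never lies in $N$.

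The lines through $x$ parametrized by $\Gamma$ form a ruled surface $\Sigma\to\Gamma$ with a map to $Y$. It has a section $\Delta$ contracted to $\nu(x)$, and a section $D$ given by $z'$. If $f$ is a fibre, then $D\equiv\Delta+bf$ with $b=L\cdot D>0$. Thus $D^2=D\cdot\Delta+b>0$, and $D$ is nef and big.

The map $z$ lifts $D$ to a curve $\widetilde D\subset\Sigma\times_YY'$, along which the projection to $\Sigma$ is \'etale. Let $\widetilde\Sigma$ be the normalization of the component containing $\widetilde D$. The preimage of $D$ in $\widetilde\Sigma$ is nef and big, so it is connected by the Hodge index theorem. But $\widetilde D$ is open and closed in this preimage. Hence $\widetilde\Sigma\to\Sigma$ has degree one and is an isomorphism. So $\Sigma\to Y$ lifts to $Y'$, and the fibre $\ell$ lifts through $z$.
\end{proof}

By Claim \ref{cl2}, the covering $\nu$ has trivial monodromy along a general line. If $\nu$ had a branch divisor, this divisor would be ample, and a general line would meet it transversally at general points. The monodromy would then be non-trivial. So $\nu$ is \'etale by purity. Since $Y$ is simply connected, $\nu$ is an isomorphism.
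\end{proof}

\section{The groups $F_4$, $E_6$, $E_7$: Proof of Theorem \ref{num}(1), (2)}\label{s5}

From now on $Y$ is as in Theorem \ref{num}. We fix a covering family of lines and a general point $x$, and write $\sK=\sK_x$ and $\sC=\sC_x$. Let $W\subset T_xY$ be the span of $\hat\sC$.

\begin{lemma}\label{lemK}
$\sK$ is a connected Fano manifold of dimension $3a+3$ with $-K_\sK=(2a+2)\psi$.
\end{lemma}

\begin{proof}
By (\ref{ac}), $c_1(\sK)=\big(\frac{a+1}2+\frac{3a+5}2-1\big)\psi=(2a+2)\psi$. A component of $\sC$ that is a linear space or a quadric would be normal, hence isomorphic to a component of $\sK$. This is impossible because $2a+2<3a+3$. So Proposition \ref{conn} applies, with $k=3a+4$.
\end{proof}

\begin{lemma}\label{reduce}
If $\sK\simeq Z_a$, then $Y\simeq X_a$.
\end{lemma}

\begin{proof}
The space $V=H^0(Z_a,\psi)^*$ has dimension $6a+8=\dim Y-1$, and $\tau$ is induced by a surjection $V\to W$. Thus $W\ne T_xY$. By Theorem \ref{known}(2), there is a non-zero skew form on $W$ vanishing on the tangent lines of $\sC$. Its pull-back to $V$ vanishes on the tangent lines of $Z_a$.

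Under the automorphism group of $Z_a$, the module $\Lambda^2V$ is the sum of a trivial and an irreducible module. The tangent lines of the Legendrian variety $Z_a$ span the latter. So the pull-back is a non-zero multiple of the symplectic form, and $V\to W$ is injective. Hence $\sC\subset\PP(T_xY)$ is the same as for $X_a$, and Theorem \ref{known}(4) applies.
\end{proof}

\noindent{\it Proof of Theorem \ref{num}(2).}
Here $\sK$ is a Fano $6$-fold with $-K_\sK=4\psi$. By \cite{Wi90}, \cite{Mu89} and \cite{Me99}, either $\sK=\PP^3\times\PP^3$ and $\psi^6=20$, or $b_2(\sK)=1$ and $\psi^6=2g-2$ with $g\le9$. For $g=5$, $\sK$ is an intersection of three quadrics in $\PP^9$. For $g=9$, it is $LG(3,6)$.

By (\ref{trans}), $\psi^2$ is $2$-divisible in $H^4(\sK,\Z)$, so $8$ divides $\psi^6$. This leaves $g=5$ and $g=9$. For $g=5$ the class $\psi^2$ generates $H^4(\sK,\Z)$ by the Lefschetz theorem, a contradiction. So $\sK\simeq Z_1$, and we conclude by Lemma \ref{reduce}. \qed

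\medskip
Now let $a\ge2$. Then $2(2a+2)>\dim\sK+2$. By \cite{Wi90}, $b_2(\sK)=1$, and $\psi$ generates ${\rm Pic}(\sK)$ since the index is at most $\dim\sK+1$. So Lemma \ref{smooth} applies to $\sK$. The lines of a covering family through a general point $u\in\sK$ form a smooth irreducible non-degenerate variety
$$\sL\subset\PP(T_u\sK)=\PP^{3a+2},\qquad\dim\sL=2a .$$
We write $H$ for its hyperplane class and $\Sec(\sL)$ for its secant variety.

\begin{proposition}\label{dich}
Let $a\ge2$, and assume that $Y\not\simeq X_a$. Then
\begin{enumerate}
\item $\Sec(\sL)=\PP^{3a+2}$;
\item $W=T_xY$;
\item $\sL$ lies on at least $3a+5$ linearly independent quadrics.
\end{enumerate}
\end{proposition}

\begin{proof}
By Zak's theorem \cite[Chapter IV]{Za93}, a smooth non-degenerate $2a$-fold in $\PP^{3a+2}$ whose secant variety is a proper subvariety is the Severi variety $S_a$. In that case $\sK\simeq Z_a$ by Theorem \ref{known}(4), and $Y\simeq X_a$ by Lemma \ref{reduce}. This proves (1).

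Let $F_j\subset{\rm Sym}^jT_u^*\sK$ be the space of leading terms of the sections of $\psi$ that vanish to order $j$ at $u$. As $u$ is general, the partial derivatives of elements of $F_{j+1}$ lie in $F_j$; one sees this by differentiating with respect to $u$. A section that is singular at $u$ vanishes on every line through $u$, so $F_2$ vanishes on $\sL$. Hence a cubic in $F_3$ is singular along $\sL$ and vanishes on $\Sec(\sL)$. By (1), $F_3=0$, and then $F_j=0$ for all $j\ge3$.

Suppose that $W\ne T_xY$. Take a local lift $\alpha(t)\in\hat\sC$ of $\tau$ near $u$. Differentiating $\omega(\alpha,\partial_i\alpha)=0$ gives
$$\omega(\partial_j\alpha,\partial_i\alpha)+\omega(\alpha,\partial_i\partial_j\alpha)=0 .$$
The first term is skew in $i,j$ and the second is symmetric, so both vanish. Thus the components of $\omega(\alpha(0),\cdot)$ are sections of $\psi$ vanishing to order at least $3$ at $u$. They are therefore zero. Since $u$ is general, $\omega=0$, contradicting Theorem \ref{known}(2). This proves (2).

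Finally, $6a+9\le h^0(\sK,\psi)=1+(3a+3)+\dim F_2$, which gives (3).
\end{proof}

\noindent{\it Proof of Theorem \ref{num}(1).}
Assume that $Y\not\simeq X_a$.

If $a=2$, then $\sL$ has codimension $4$. By Castelnuovo's bound it lies on at most $\binom52=10$ independent quadrics. This contradicts Proposition \ref{dich}(3).

Let $a=4$, so that $\sL$ is an $8$-fold in $\PP^{14}$, of degree $\delta\ge7$. A general finite linear section in $\PP^6$ lies on at least $17$ independent quadrics, so it imposes at most $28-17=11$ conditions on quadrics. Its points are in linearly general position and impose at least $\min(\delta,13)$ conditions. Hence $\delta\le11$.

By Clifford's theorem, a general curve section in $\PP^7$ is non-special. Its genus $g$ is thus at most $\delta-7$, and $2g-2<\delta$. By the Barth--Larsen theorem \cite{La73}, ${\rm Pic}(\sL)=\Z H$. Writing $-K_\sL=iH$, we have $2g-2=(7-i)\delta$, so $i\ge7$. But a Fano $8$-fold of index at least $7$ has degree at most $4$, by \cite{KO73} and \cite[Theorem 8.11]{Fj90}. This is a contradiction. \qed

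\section{The group $E_8$: Proof of Theorem \ref{num}(3)}\label{s6}

Throughout this section $a=8$, and we assume that $Y\not\simeq X_8$. Then $\sL\subset\PP^{26}$ has dimension $16$, and Proposition \ref{dich} holds. By \cite{La73}, the restriction $H^j(\PP^{26},\Z)\to H^j(\sL,\Z)$ is an isomorphism for $j\le6$. In particular ${\rm Pic}(\sL)=\Z H$, and we write
$$-K_\sL=iH,\qquad i\in\Z .$$
For a projective variety $S$, let $\aut(\hat S)$ be the Lie algebra of the group of linear automorphisms of its cone. We shall bound $\dim\aut(\hat\sL)$ from above and from below, and the two bounds will be incompatible.

\begin{lemma}\label{even}
The integer $i$ is even.
\end{lemma}

\begin{proof}
The coefficients $y_1,y_2,y_4$ in (\ref{ac}) are the same for $Y$ and $X_8$. Let $y_3(Y)=y_3(X_8)+t$. By (\ref{ac}), the coefficients of $\ch_1,\ch_2,\ch_3$ for $\sK$ exceed those for $Z_8$ by $0$, $t$, $t/2$. Applying (\ref{ac}) again, the coefficients of $\ch_1$ and $\ch_2$ for $\sL$ both exceed those for $S_8$ by $t$.

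The variety $S_8$ has index $12$, and $H^4(S_8,\Z)=\Z H^2$. So $\ch_2(S_8)=cH^2$ with $c\in\Z$. Thus $t=i-12$ and
$$c_2(\sL)=\Big(\frac{i^2}2-c-t\Big)H^2 .$$
The coefficient is an integer, so $i$ is even.
\end{proof}

Let $B$ be the blow-up of $\sL\times\sL$ along the diagonal, with exceptional divisor $R$. Let $H_1,H_2$ be the two pull-backs of $H$. A point of $B$ is a pair of points of $\sL$ together with the secant or tangent line that they define. These lines form a $\PP^1$-bundle $\mathcal S=\PP(\mathcal V)\to B$, with $\det\mathcal V^*=H_1+H_2-R$. The natural map $\mathcal S\to\PP^{26}$ is surjective by Proposition \ref{dich}(1).

Choose a dense open set $U\subset\PP^{26}\setminus\sL$ over which this map is smooth and no component of a fibre lies over $R$. For $v\in U$, the fibre $E_v\subset B$ is called the {\it entry locus} of $v$. It is smooth of pure dimension $7$. Its first projection $p_1:E_v\to\sL$ is finite, because the line is determined by $v$ and the first point.

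\begin{lemma}\label{entry}
$K_{E_v}=(16-2i)\,p_1^*H$.
\end{lemma}

\begin{proof}
Let $h$ be the pull-back to $\mathcal S$ of the hyperplane class. Then
$$K_{\mathcal S}=-i(H_1+H_2)+15R+(H_1+H_2-R)-2h .$$
On $E_v$ we have $h=0$. Since $v\notin\sL$, we also have $\mathcal V\simeq\sO\oplus H_1^{-1}\simeq\sO\oplus H_2^{-1}$ there. Hence $H_1=H_2=R$ on $E_v$, and the formula follows.
\end{proof}

\begin{proposition}\label{upper}
$\dim\aut(\hat\sL)\le153$.
\end{proposition}

\begin{proof}
Suppose first that $i\ge10$. Then Lemma \ref{smooth} applies to $\sL$. We use a theorem of Fu--Ou--Xie \cite{FOX18}: if an $m$-dimensional Fano manifold of Picard number one has smooth, irreducible and non-degenerate $\sC_x$, then its automorphism group has dimension at most $m(m+1)/2$, unless it is $\PP^m$, a quadric or $G(2,5)$. These exceptions are excluded by $m=16$ and $h^0(\sL,H)\ge27$. Hence $\dim\aut(\hat\sL)\le137$.

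By Lemma \ref{even} we may now assume $i\le8$. Then $K_{E_v}$ is nef, so a connected linear algebraic group can only act trivially on $E_v$. Suppose that $\xi\in\aut(\hat\sL)$ kills a vector over $v\in U$. Then $\xi$ fixes three distinct points on each secant line through $v$, so it vanishes on the corresponding plane. We conclude:
\begin{equation}\label{closed}
\text{if }v\in U\cap\PP(\ker\xi),\text{ then }p_1(E_v)\subset\PP(\ker\xi).
\end{equation}

Assume that $\dim\aut(\hat\sL)>153=9\cdot17$. As $\xi\alpha\in\hat T_\alpha$ for $\alpha\in\hat\sL$, some $\xi\ne0$ kills nine general vectors of $\hat\sL$. Put $\mathcal N=\sL\cap\PP(\ker\xi)$. Let $\epsilon\ge1$ be the codimension of $\mathcal N$ in $\sL$, and let $c$ be the rank of $\xi$.

The nine points span a $\PP^8$. It meets $U$, and it meets $\sL$ in a finite set by the general position theorem. A general hyperplane $\Lambda$ in this $\PP^8$ meets $U$ and misses $\sL$. The part of $\mathcal S$ over $\Lambda\cap U$ has dimension $14$. Away from $R$, it maps to $\sL$ under $p_1$ with finite fibres. Indeed, for $p\in\sL$ the set $\sL\cap\langle\Lambda,p\rangle$ misses the hyperplane $\Lambda$ and so is finite. By (\ref{closed}), $\dim\mathcal N\ge14$, that is, $\epsilon\le2$.

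The part of $\mathcal S$ over $U\cap\PP(\ker\xi)$ has dimension $33-c$. By (\ref{closed}), both end points of its lines lie on $\mathcal N$. Thus $33-c\le2(16-\epsilon)+1$, that is, $c\ge2\epsilon$.

Cut $\sL$ by $\epsilon$ general hyperplanes containing $\PP(\ker\xi)$. We obtain a complete intersection $\mathcal N'$ of class $H^\epsilon$ that contains a component of $\mathcal N$ of the same dimension. Since $H^\epsilon$ generates $H^{2\epsilon}(\sL,\Z)$, the scheme $\mathcal N'$ equals that component. The Koszul complex and $H^1(\sL,-H)=0$ show that only $\epsilon$ independent linear forms vanish on $\mathcal N'$. Hence $c\le\epsilon$, a contradiction.
\end{proof}

For the lower bound we use the following notion; compare \cite{HM05}.

\begin{definition}
A {\it prolongation} of an irreducible variety $S\subset\PP(V)$ is a non-zero symmetric bilinear map $A:V\times V\to V$ such that
\begin{enumerate}
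\item $A_v:=A(v,\cdot)$ lies in $\aut(\hat S)$ for all $v\in V$;
\item $A_\alpha\alpha=\lambda(\alpha)\alpha$ for all non-zero $\alpha\in\hat S$, for some function $\lambda$.
\end{enumerate}
\end{definition}

Let $\alpha$ be a smooth point of $\hat S$. Then $A_\alpha v=A_v\alpha\in\hat T_\alpha$, and differentiating (2) gives
\begin{equation}\label{weights}
A_\alpha V\subset\hat T_\alpha,\qquad 2A_\alpha\xi=\lambda(\alpha)\xi+d\lambda(\xi)\alpha\quad(\xi\in\hat T_\alpha).
\end{equation}

\begin{lemma}\label{prol}
Let $M$ be as in Section \ref{s3}, with $\sK_x$ irreducible. If $\sC_x$ has no prolongation for general $x$, then the vector fields on $M$ vanishing at a general point $x$ inject into $\aut(\hat\sC_x)$ by their linear parts.
\end{lemma}

\begin{proof}
Over a dense open subset of $M$, the spaces $\mathfrak a^j_x$ of vector fields vanishing to order at least $j$ at $x$ form vector bundles. Differentiate a local section of $\mathfrak a^j$ in a direction $v$. The result lies in $\mathfrak a^{j-1}_x$, and its term of degree $j-1$ is $-\partial_v$ of the original term of degree $j$.

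So if $\mathfrak a^2_x\ne0$, there is a field vanishing to order exactly two. Let $A$ be its quadratic term. Each $A_v$ is the linear part of a field vanishing at $x$, so $A_v\in\aut(\hat\sC_x)$. Our field acts trivially on $\sC_x$, hence on $\sK_x$. It is therefore tangent to all lines of the family through $x$, which gives $A_\alpha\alpha\in\C\alpha$. So $A$ is a prolongation.
\end{proof}

\begin{lemma}\label{euler}
Let $S\subsetneq\PP(V)$ be irreducible and non-degenerate of dimension $s$. Assume that its normalization $S'$ is smooth, with $-K_{S'}=jH$ for the hyperplane class $H$. Suppose that $S$ has a prolongation with $\lambda\not\equiv0$. Then, in linear coordinates centred at a general point, $S$ is the closure of the graph of a homogeneous quadratic map $q$. The image $F$ of the projectivized map $q$ satisfies
$$\dim F=2s-2j,\qquad\dim\Sec(S)=s+1+\dim F .$$
\end{lemma}

\begin{proof}
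Let $\alpha\in\hat S$ be general. By (\ref{weights}), $A_\alpha$ is diagonalizable with eigenvalues $\lambda(\alpha)$, $\lambda(\alpha)/2$ and $0$. It yields an action of $\C^*$ on $V=\C\alpha\oplus V_1\oplus V_2$ with weights $0,1,2$, where $\C\alpha\oplus V_1=\hat T_\alpha$. This action preserves $S$ and lifts to $S'$.

Near $[\alpha]$, the variety $S$ is the graph of an equivariant map $q:V_1\to V_2$, which must be quadratic. So $F$ is the image of the projection of $S$ from $\hat T_\alpha$, and the second formula is Terracini's lemma.

The closure $C$ of a general orbit in $S'$ has $H\cdot C=2$. It runs from $[\alpha]$, where all tangent weights are $1$, to the sink, which is finite over $F$. We claim that all normal weights at the sink are $-1$. Otherwise some orbit ending at the sink has a stabilizer of order $w\ge2$. The weights of $H$ at its two ends differ by a positive multiple of $w$, so it starts at $[\alpha]$. But the orbits starting at $[\alpha]$ have trivial stabilizers. This proves the claim.

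Comparing the weights of $-K_{S'}$ at the two ends of $C$ gives $2j=s+(s-\dim F)$.
\end{proof}

\begin{lemma}\label{noL}
The variety $\sL$ has no prolongation.
\end{lemma}

\begin{proof}
Let $A$ be one. If $\lambda\not\equiv0$, Lemma \ref{euler} gives $26=17+(32-2i)$, which is absurd.

So $\lambda\equiv0$, and $A_\alpha^2=0$ for all $\alpha\in\hat\sL$ by (\ref{weights}). Take a general vector $v$, and write $v=\alpha+\beta$ according to a general point of any component of $E_v$. The vector $\gamma=A_\alpha\beta=\frac12A_vv$ is non-zero and depends only on $v$. The vectors
$$\alpha-t\gamma=\exp(-tA_\beta)\alpha,\qquad\beta+t\gamma=\exp(tA_\alpha)\beta$$
lie in $\hat\sL$ and have sum $v$. Note that $\gamma\notin\C\alpha$, since $v\notin\hat\sL$. So these vectors describe a rational curve of $H$-degree one in $E_v$. For $t\to\infty$, the curve tends to the point of $B$ given by $([\gamma],[\gamma])$ and the line $\langle v,\gamma\rangle$.

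Thus $E_v$ is covered by curves of degree one through a single point. In particular it is connected, and these curves have anticanonical degree at least $8$. By Lemma \ref{entry} and \cite{KO73}, $(E_v,p_1^*H)\simeq(\PP^7,\sO(1))$. Then $p_1(E_v)$ is a linear subspace of $\sL$ containing $[\alpha]$ and $[\beta]$. So $v\in\hat\sL$, a contradiction.
\end{proof}

\begin{lemma}\label{noC}
The variety $\sC\subset\PP(T_xY)$ has no prolongation.
\end{lemma}

\begin{proof}
Recall that $\sC$ is non-degenerate by Proposition \ref{dich}(2). Let $A$ be a prolongation.

Suppose that $\lambda\equiv0$. For general $\alpha\in\hat\sC$, the endomorphism $A_\alpha$ is non-zero and kills $\hat T_\alpha$. It defines a non-zero vector field on $\sK$ vanishing to order at least two at a general point. This contradicts Lemmas \ref{prol} and \ref{noL}.

So $\lambda\not\equiv0$. Lemma \ref{euler}, with $s=27$ and $j=18$, gives a quadratic map
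$$q:\PP(T_u\sK)=\PP^{26}\dashrightarrow F,\qquad\dim F=18 .$$
Its components belong to the space $F_2$ from the proof of Proposition \ref{dich}, so they vanish on $\sL$. Hence $q$ contracts every secant line of $\sL$ on which it is defined.

Let $v\in\PP^{26}$ be general. The fibre of $q$ through $v$ is smooth of dimension $8$ at $v$. It contains the cone of secant lines through $v$, which also has dimension $8$. So this cone is smooth at its vertex, and is a linear space $P=\PP^8$.

Some component of $q$ does not vanish at $v$, and it cuts out a quadric $Q\subset P$ containing $\sL\cap P$. Every line in $P$ through $v$ is secant or tangent to $\sL$, so it meets $\sL$ exactly in its intersection with $Q$. The general such line is not tangent, so $Q$ is reduced. Sending a point of $Q$ to its line through $v$ and the residual point defines an inverse to $p_1:E_v\to Q$. Thus $E_v$ is a smooth quadric of dimension $7$, and $K_{E_v}=-7\,p_1^*H$. This contradicts Lemma \ref{entry}, as $16-2i$ is even.
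\end{proof}

\noindent{\it Proof of Theorem \ref{num}(3).}
By Lemmas \ref{prol} and \ref{noC},
$$\dim\aut(\hat\sC)\ge h^0(Y,T_Y)-57\ge191 .$$
Only the scalars in $\aut(\hat\sC)$ act trivially on $\sK$, so $h^0(\sK,T_\sK)\ge190$. By Lemmas \ref{prol} and \ref{noL},
$$\dim\aut(\hat\sL)\ge190-27=163 .$$
This contradicts Proposition \ref{upper}. Hence $Y\simeq X_8$, and the proofs of Theorems \ref{num} and \ref{main} are complete. \qed

\section{Speculation on the orthogonal groups}

For $G=SO_m$ with $m\ge7$, the adjoint variety is the Grassmannian $OG(2,m)$ of isotropic planes, of odd dimension $2m-7$. The proof of Proposition \ref{top} applies to it without change. So a compact K\"ahler manifold homeomorphic to $OG(2,m)$ is Fano of index $m-3$, and it has at least $\binom m2$ independent vector fields.

However, $b_4\ge2$ in this case, and $\ch_2$ need not be a multiple of $L^2$. Then formula (\ref{ac}) does not apply as stated, and we cannot conclude that the family of lines through a point is Fano. For $m=7$ there is a second K\"ahler structure, by \cite{PP10}.

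\begin{question}\label{que}
Is the Pasquier--Perrin variety the only non-homogeneous compact K\"ahler manifold homeomorphic to an adjoint variety with $b_2=1$?
\end{question}

\end{document}
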